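# Super-Brownian motion determines its genealogy in dimension four: a sharp criterion for all critical branching mechanisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Barlow and Perkins (1994) proved that historical Brownian motion can be recovered from super-Brownian motion when $d\ge5$. They outlined a proof that it cannot when $d\le3$, and left $d=4$ open. We prove that it can be recovered when $d=4$. More generally, for every critical branching mechanism $\psi$, recovery is possible if and only if $d\geq 3$ and $\int_{|x|<1}\psi(|x|^{2-d})\,dx=\infty$. When this test fails and the population dies out in finite time, even the position of the ancestor whose family dies last cannot be recovered.

## 1. Introduction

Fix a critical branching mechanism
$$
\psi(u)=\tfrac12\sigma^2u^2+\int_0^\infty(e^{-ur}-1+ur)\,\nu(dr),\qquad \int_0^\infty (r\wedge r^2)\,\nu(dr)<\infty,\qquad\psi\not\equiv0 .
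$$
Let $X$ be a $\psi$-super-Brownian motion ($\psi$-SBM) in $\mathbb R^d$, started from a finite measure $\mu\neq0$, and let $H$ be its historical process [DP, Dy2]. Thus $H_t$ is a finite measure on continuous paths $y$ stopped at time $t$, the ancestral lines of the living population, and $X_t=H_t(y_t\in\cdot)$. Write $\mathcal F^X_t\subset\mathcal F^H_t$ for the completed natural filtrations. The question is whether they are equal.

For $s<t$, define the *progeny measure*
$$
m_{s,t}=H_t(y_s\in\cdot).
$$
Under Grey's condition $\int^\infty du/\psi(u)<\infty$, the population dies out in finite time. On $\{X_s\ne0\}$, exactly one ancestor alive at time $s$ then has a progeny that outlives all the others [La, §4]. Following Labbé, we call its position $\mathsf e_s$ the *primitive Eve*. On $\{X_s=0\}$ we give $\mathsf e_s$ a cemetery value.

Our criterion is
$$
d\ge3\quad\text{and}\quad\int_1^\infty\psi(u)\,u^{-\frac{2d-2}{d-2}}\,du=\infty. \tag{D}
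$$
The substitution $u=|x|^{2-d}$ gives the form in the abstract. Since $\psi(u)=O(u^2)$ at infinity, (D) forces $d\ge4$.

**Theorem 1.**

(a) *If (D) holds, then $\mathcal F^H_t=\mathcal F^X_t$ for every $t\ge0$.*

(b) *If (D) fails, then for all $0<s<t$, neither $m_{s,t}$ nor $H_t$ is $\mathcal F^X_\infty$-measurable. If Grey's condition also holds, then $\mathsf e_s$ is not $\mathcal F^X_\infty$-measurable for any $s>0$.*

Evaluating the integral, using $e^{-z}-1+z\asymp z\wedge z^2$, gives the following.

**Corollary 2.** *For binary branching, $X$ determines $H$ if and only if $d\ge4$. For $\psi(u)=u^{1+\beta}$ with $0<\beta\le1$, it does so if and only if $d\ge2+2/\beta$. For general $\psi$, it does so*

- *never, when $d\le3$;*
- *if and only if $\sigma>0$ or $\int_0^1r^2\log(1/r)\,\nu(dr)=\infty$, when $d=4$;*
- *if and only if $\sigma>0$ or $\int_0^1r^{d/(d-2)}\nu(dr)=\infty$, when $d\ge5$.*

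### Previous results and what is new

To my knowledge, the best previous results are those of Barlow and Perkins [BP]. For binary branching they proved recovery for $d\ge5$, outlined a proof of non-recovery for $d\le3$, and explicitly left $d=4$ unresolved. They also gave some extensions to $(1+\beta)$-stable branching.

The difficulty is that unrelated families meet. With binary branching, two independent SBMs can collide whenever $d\le5$ [BEP]. Evans and Perkins [EP1, EP2] showed that models in which two populations kill each other through their collision local time exist for $d\le3$ but not for $d\ge4$. Recovery requires more: every possible way of exchanging ancestry at collisions must be excluded.

The new results here are:

1. recovery in the open case $d=4$;
2. a necessary and sufficient test in every dimension, with no regular variation, second moment, extinction or compact support assumption;
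3. a complete proof of non-recovery whenever the test fails, in a form that applies even to the primitive Eve.

### Method

A related result is due to Labbé [La, Theorems 5–7]: the genealogy of a branching population is a pathwise function of its flow of progeny measures. He obtains it by ranking ancestors by persistence and following their descendants through the flow. In his non-spatial setting the flow is given. Here positions serve as labels, and we ask whether the flow itself is a function of $X$.

We reduce both halves of Theorem 1 to a two-colour question. Colour the population at time $s$ according to whether it lies in a set $A$, and let colours be inherited. Does the uncoloured process determine the colours?

Under (D) we show that two adapted colourings of the same process must coincide. The guiding fact, also central to [EP1] in the binary case, is that a Brownian path avoids an independent population. When (D) fails, we move a line of descent from one colour to the other at a collision point, without changing the sum.

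## 2. Standard facts

Let $p_t$ and $P_t$ be the heat kernel and semigroup of $\frac12\Delta$. For a measure $m$, write $m(\varphi)=\int\varphi\,dm$ and $P_tm(x)=\int p_t(x-y)\,m(dy)$. Under $\Pi_m$, the path $\xi$ is a Brownian motion with initial measure $m$. We use the Gaussian bound
$$
\int_{|x|>r}p_t(x)\,dx\le2^{d/2}e^{-r^2/4t}. \tag{2.1}
$$
The function $\psi$ is increasing and convex, $\psi'$ is concave, and $\psi(0)=\psi'(0)=0$. Hence
$$
\psi(au)\le(a+a^2)\psi(u)\qquad(a,u\ge0). \tag{2.2}
$$

We use four standard facts; see [DP, Dy1, Dy2, ER, Li].

**(F1) Laplace functionals.** For bounded $\varphi\ge0$ we have $Ee^{-X_t(\varphi)}=e^{-\mu(V_t\varphi)}$, where $u_t=V_t\varphi$ solves $\partial_tu=\frac12\Delta u-\psi(u)$ with $u_0=\varphi$. Also $0\le V_t\varphi\le P_t\varphi$ and $EX_t(\varphi)=\mu(P_t\varphi)$. The process $X$ is càdlàg and has no fixed discontinuities.

For a finite measure $\eta$ on $[0,\infty)\times\mathbb R^d$, there is a superprocess $X^\eta$ with immigration $\eta$. Write $\langle X,f\rangle=\int X_t(f_t)\,dt$. If $f\ge0$ is bounded and vanishes for large times, then
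$$
Ee^{-\langle X^\eta,f\rangle}=e^{-\eta(u^f)},\qquad u^f_s+\int_s^\infty P_{r-s}\psi(u^f_r)\,dr=\int_s^\infty P_{r-s}f_r\,dr .
$$
The choice $\eta=\delta_0\otimes\mu$ gives $X$. Once immigration has stopped, $X^\eta$ evolves as a $\psi$-SBM with mean total mass $\eta(1)$.

**(F2) Branching property.** For $t\ge s$ and Borel $A$, put $X^{s,A}_t=H_t(y_s\in A,\ y_t\in\cdot)$. Given $\mathcal F^H_s$, the processes $X^{s,A}_{s+\cdot}$ and $X^{s,A^c}_{s+\cdot}$ are independent $\psi$-SBMs started from $1_AX_s$ and $1_{A^c}X_s$.

**(F3) Martingale measure** ([ER], [Li, Ch. 7]). Suppose $X$ is a $\psi$-SBM that is Markov with respect to a filtration $(\mathcal F_t)$. The martingales
$$
X_t(\varphi)-X_0(\varphi)-\int_0^tX_r(\tfrac12\Delta\varphi)\,dr,\qquad\varphi\in C_b^2,
$$
extend to a stochastic integral $M(h)$ of bounded predictable functions $h(r,y)$ with bounded time support. Its continuous part has quadratic variation $\sigma^2\langle X,h^2\rangle$. Its discontinuous part is the compensated sum over the jumps of $X$. These are atoms of mass $v$ at $(r,y)$, with compensator $dr\,X_r(dy)\,\nu(dv)$. For bounded $\varphi$ and $s<t$,
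$$
X_t(\varphi)=X_s(P_{t-s}\varphi)+M\big(1_{(s,t]}(r)P_{t-r}\varphi(y)\big). \tag{2.3}
$$

We record a consequence. Since $e^{-z}-1+z\ge(z\wedge z^2)/3$, every $\lambda>0$ satisfies
$$
\sigma^2+\int_{v\le1/\lambda}v^2\nu(dv)\le\frac{3\psi(\lambda)}{\lambda^2},\qquad\int_{v>1/\lambda}v\,\nu(dv)\le\frac{3\psi(\lambda)}\lambda .
$$
Estimate the continuous part and the small jumps in $L^2$, and the large jumps in $L^1$. For $h$ vanishing on $[0,s]$, this gives
$$
E\big[|M(h)|\,\big|\,\mathcal F_s\big]\le\Big(\frac{3\psi(\lambda)}{\lambda^2}E[\langle X,h^2\rangle|\mathcal F_s]\Big)^{1/2}+\frac{6\psi(\lambda)}{\lambda}E[\langle X,|h|\rangle|\mathcal F_s]. \tag{2.4}
$$
In particular, $M$ is $L^1$-continuous under bounded pointwise convergence on a bounded time interval. By the monotone class theorem, linear identities therefore need only be checked on *elementary* integrands $Z1_{(s,t]}(r)\varphi(y)$, where $Z$ is bounded and $\mathcal F_s$-measurable and $\varphi\in C_b^2$.

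**(F4) Palm formula.** For $f$ as in (F1) and a measurable function $G\ge0$ of the path up to time $t$,
$$
E\big[H_t(G)e^{-\langle X,f\rangle}\big]=E\big[e^{-\langle X,f\rangle}\big]\;\Pi_\mu\Big[G(\xi)\exp\Big(-\int_0^t\psi'(u^f_r(\xi_r))\,dr\Big)\Big].
$$
This is the Feynman–Kac formula for the derivative of the log-Laplace equation of $H$.

## 3. Choice of scales

Sections 3–6 assume (D). To a level $\lambda>0$ we associate
$$
\delta=\lambda/\psi(\lambda),\qquad\varepsilon=\lambda\delta^{d/2}.
$$
By convexity,
$$
\psi(u)\ge(u-\lambda)/\delta\qquad\text{for all }u\ge0. \tag{3.1}
$$

The integral in (D) is familiar from the theory of isolated singularities of $\Delta w=\psi(w)$; see [VV]. We use it only through the next lemma.

**Lemma 3.** *Let $\theta\in(0,1]$. There is a radially decreasing function $w\in C^2(\mathbb R^d\setminus\{0\})$ with*
$$
0<w(x)\le\theta(1+|x|^{1-d}),\qquad\Delta w\le\psi(w),
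$$
*and a sequence of pairs $(R,K)\in(0,1)\times[1,\infty)$ with the following property. Let $\lambda$ be the value of $w$ on $\{|x|=R\}$, and put $S=R/\sqrt\delta$. Along the sequence, $\lambda\to\infty$, $\delta\to0$, $S\to\infty$, and*
$$
K\varepsilon\to0,\qquad K^{-1/8}\varepsilon/\delta\to0,\qquad Ke^{-S/20}\varepsilon/\delta\to0. \tag{3.2}
$$

*Proof.* Put $\rho=1/(d-2)$ and $\alpha=2+2\rho$, so that the integrand in (D) is $\psi(u)u^{-\alpha}$. Set $F(g)=\theta g$ for $0<g\le1$, and continue $F$ as a $C^2$ function by
$$
F''(g)=\big(1\wedge(g-1)^+\big)\min\Big\{\rho^2g^{-\alpha}\psi(F(g)),\ \frac{\rho F(g)}{9g^2}\Big\}.
$$
The right side is locally Lipschitz and of at most linear growth in $F$, so the solution exists for all $g$.

Put $q=F'$ and $\kappa=F/g$. Convexity gives $\theta\le\kappa\le q$, and hence $q'\le\rho q/(9g)$. It follows that $(gq)'\le2F'$. Integrating these two inequalities gives
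$$
q/2\le\kappa\le q\le\theta g^{\rho/9}\qquad(g\ge1). \tag{3.3}
$$

Define $w(x)=F(|x|^{2-d})$. The bound on $w$ follows from (3.3). Since $g=|x|^{2-d}$ is harmonic and $|\nabla g|^2=\rho^{-2}g^\alpha$, we have $\Delta w=\rho^{-2}g^\alpha F''(g)\le\psi(w)$.

For $R=g^{-\rho}$ we have $\lambda=F(g)$ and $S^2=g^{2-\alpha}\psi(F)/F$. Thus, for $g\ge2$,
$$
q'=Fg^{-2}\min\{\rho^2S^2,\rho/9\}.
$$
We claim that $\limsup_{g\to\infty}S^2\kappa^{-\rho}=\infty$. Suppose not. Then $S^2q^{-\rho}$ is bounded for large $g$, and it is also at most $\theta^{-\rho}S^2$. The minimum above is therefore at least $cS^2q^{-\rho}$ for some $c>0$. By (3.3),
$$
q'\ge c\,g^{-\alpha}\psi(F)q^{-\rho}=c\,\kappa^\alpha q^{-\rho}F^{-\alpha}\psi(F)\ge c'q^{2+\rho}F^{-\alpha}\psi(F).
$$
Equivalently, $q^{-1-\rho}q'\ge c'F^{-\alpha}\psi(F)F'$. The left side is integrable at infinity, while the right side is not, by (D). This proves the claim.

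Choose $g\to\infty$ with $S^2\kappa^{-\rho}\to\infty$, and set $K=(1\vee\kappa)^8$. Then $\lambda\to\infty$, $R\to0$, $S\to\infty$ and $\delta=R^2/S^2\to0$. Moreover,
$$
\varepsilon/\delta=\kappa S^{2-d},\qquad1\vee\kappa\le R^{-1/9},\qquad 1\vee\kappa\le S^{2/\rho}\ \text{ eventually}.
$$
So the three quantities in (3.2) are eventually at most $RS^{-d}$, $S^{2-d}$ and $S^{18/\rho}e^{-S/20}$, respectively. ∎

In Sections 4 and 5, limits in $\delta$ are taken along this sequence. Constants $C$ may depend on $d$, the initial masses, fixed times and test functions. They do not depend on $\theta$ or on the position in the sequence.

## 4. Overlap and avoidance estimates

**Lemma 4.** *Let $X$ be a $\psi$-SBM, and let $\tau>0$ and $\gamma\in(0,1]$. If $\lambda\ge1$ and $\delta\le1$, then for all $t\ge\tau$ and $x\in\mathbb R^d$,*
$$
E\big[(1\wedge\varepsilon P_{2\delta}X_t(x))^\gamma\big]\le C_\gamma\,\varepsilon .
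$$

*Proof.* Write $a=\varepsilon P_{2\delta}X_t(x)$. Since $E(1\wedge a)^\gamma\le\sum_{L\ge1}e^{-\gamma(L-1)}P(a>e^{-L})$, it suffices to prove
$$
P(a>e^{-L})\le C\varepsilon L^d\qquad(L\ge1).
$$
If $L\delta>\tau/2$, then $\varepsilon L^d\ge(\tau/2)^d$ and the bound is trivial. So assume $L\delta\le\tau/2$.

By (3.1) and comparison, $V_r\varphi\le\lambda+e^{-r/\delta}P_r\varphi$. Since $\varepsilon p_{2\delta}\le\lambda$, the function $v=V_{L\delta}(e^L\varepsilon p_{2\delta})$ satisfies
$$
v\le\min\{2\lambda,\ e^L\varepsilon p_{(L+2)\delta}\}.
$$
Use the first bound on the ball of radius $4L\sqrt\delta$, and the second bound with (2.1) outside it. This gives $\|v\|_1\le C\varepsilon L^d$. By (F1),
$$
P(a>e^{-L})\le2E\big[1-e^{-e^La}\big]\le2X_0(1)\,\|P_{t-L\delta}v\|_\infty\le C\varepsilon L^d.\qquad∎
$$

For the rest of this section, $X^1$ and $X^2$ are independent $\psi$-SBMs started from finite measures $\mu_1$ and $\mu_2$.

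**Lemma 5.** *For each $t>0$, the measures $X^1_t$ and $X^2_t$ are almost surely mutually singular.*

*Proof.* Put $a=\varepsilon P_{2\delta}X^1_t$ and $b=\varepsilon P_{2\delta}X^2_t$. By Lemma 4, $E\sqrt a\le E(1\wedge a)^{1/2}+Ea\le C\varepsilon$ uniformly in $x$, and likewise for $b$. For $0\le\varphi\in C_c(\mathbb R^d)$,
$$
E\,(X^1_t\wedge X^2_t)(P_{2\delta}\varphi)\le\varepsilon^{-1}\int\varphi\;E\sqrt a\;E\sqrt b\;dx\le C\varepsilon .
$$
Both $\delta$ and $\varepsilon$ tend to $0$, so $X^1_t\wedge X^2_t=0$ almost surely. ∎

Now fix $0<\tau<T$, and put
$$
n=\lfloor(T-\tau)/\delta\rfloor,\qquad t_k=T-(n-k)\delta,\qquad a_k=\varepsilon P_{2\delta}X^1_{t_k},\qquad b_k=\varepsilon P_{2\delta}X^2_{t_k}.
$$
Thus $t_0\in[\tau,\tau+\delta)$ and $t_n=T$. Let $B$ be an independent Brownian motion started at $0$, and define
$$
\pi(y)=P\big(b_k(y+B_{(k+1)\delta})>1/K\ \text{ for some }0\le k<n\ \big|\ X^2\big).
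$$
The next lemma says that a Brownian path rarely meets the regions where $X^2$ has appreciable density.

**Lemma 6.** $\displaystyle\limsup_{\delta\to0}\int P_{t_0+\delta}\mu_1(y)\,E\pi(y)\,dy\le C\theta$.

*Proof.* **Step 1: a log-Laplace bound.** Put $N_k=B_{(k+1)\delta}-B_{k\delta}$, and define random functions by
$$
u_n=0,\qquad u_k=(K\varepsilon p_{2\delta}+V_\delta u_{k+1})(\cdot-N_k).
$$
Let $\Sigma=K\sum_{k<n}b_k(y+B_{(k+1)\delta})$. The Markov property and translation invariance give
$$
E[e^{-\Sigma}\mid B]=\exp\big(-\mu_2(V_{t_0}[u_0(\cdot-y)])\big).
$$
On the event defining $\pi(y)$ we have $\Sigma>1$. Hence
$$
E\pi(y)\le2E[1-e^{-\Sigma}]\le2\int P_{t_0}\mu_2(y+x)\,Eu_0(x)\,dx .
$$
The integral in the lemma is therefore at most $2\int J\,Eu_0$, where
$$
J(x)=\int P_{t_0+\delta}\mu_1(y)\,P_{t_0}\mu_2(y+x)\,dy,\qquad\|J\|_1+\|J\|_\infty\le C. \tag{4.1}
$$

**Step 2: averaging in the frame of $B$.** For $0\le j<n$ and $0\le r<\delta$, set
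$$
z(j\delta+r)=P_r\,E[V_ru_{n-j}],\qquad z(n\delta)=Eu_0 .
$$
Then $z(0)=0$. Since $N_k$ is independent of $u_{k+1}$, the function $z$ jumps by $K\varepsilon p_{3\delta}$ at each of the times $\delta,\dots,n\delta$. Between these times, Jensen's inequality gives
$$
\partial_tz=\Delta z-P_rE[\psi(V_ru_{n-j})]\le\Delta z-\psi(z).
$$
The $u_k$ are bounded by the constant $nK\lambda$, so interior parabolic estimates justify the differentiation.

**Step 3: comparison with $w$.** The function
$$
\zeta(t)=K\varepsilon\sum_{1\le j\le t/\delta}e^{-(t-j\delta)/\delta}\,p_{3\delta+2(t-j\delta)}
$$
has the same jumps as $z$, and solves $\partial_t\zeta=\Delta\zeta-\zeta/\delta$ between them. So $v=z-\zeta$ is bounded and continuous, $v(0)=0$, and
$$
(\partial_t-\Delta)v\le\zeta/\delta-\psi(z). \tag{4.2}
$$
By (3.1) the right side is at most $(\lambda-v)/\delta$. The maximum principle gives $v\le\lambda$ everywhere.

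Let $\omega\ge0$ be the bounded solution of $(\partial_t-\Delta)\omega=\delta^{-1}\zeta1_{\{|x|>R\}}$ with $\omega(0)=0$. Consider $v-\omega-w$ on $\{|x|\ge R\}$. It is bounded, and it is nonpositive at time $0$ and on $\{|x|=R\}$. Where it is positive we have $z>w$, so (4.2) gives
$$
(\partial_t-\Delta)(v-\omega-w)\le\psi(w)-\psi(z)\le0 .
$$
By the maximum principle, $v\le\omega+w$ on $\{|x|\ge R\}$. Inside the ball, $v\le\lambda\le w$. Therefore
$$
Eu_0\le w+\zeta(n\delta)+\omega(n\delta).
$$

We have $\|\zeta(n\delta)\|_1\le2K\varepsilon$. By (2.1), for $S\ge1$,
$$
\|\omega(n\delta)\|_1\le2^{d/2}nK\varepsilon\int_0^\infty\exp\Big(-r-\frac{S^2}{12+8r}\Big)dr\le CK\frac\varepsilon\delta e^{-S/20},
$$
where we split the integral at $r=S$. Both norms tend to $0$ by (3.2). Finally, $\int Jw\le C\theta$ by (4.1) and the bound on $w$. ∎

## 5. Uniqueness of the colouring

Call $(X^1,X^2)$ an *$(\mathcal F_t)$-pair* if it is càdlàg and adapted and, for each $s$, given $\mathcal F_s$, the processes $X^1_{s+\cdot}$ and $X^2_{s+\cdot}$ are independent $\psi$-SBMs started from $X^1_s$ and $X^2_s$. By right-continuity and (F1), this property is preserved by the usual augmentation of the filtration.

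**Proposition 7.** *Let $\mu_1\perp\mu_2$. Let $(X^1,X^2)$ and $(Y^1,Y^2)$ be $(\mathcal F_t)$-pairs, both started from $(\mu_1,\mu_2)$. If $X^1+X^2=Y^1+Y^2$, then $X^1=Y^1$ almost surely.*

*Proof.* Write $X$ for the common sum. Let $M^i$ and $\widetilde M^i$ be the martingale measures of $X^i$ and $Y^i$.

**Step 1: the noise of $Y^1$.** Let $Q_j(x)$ be the dyadic cube of generation $j$ containing $x$. With $0/0=0$, put
$$
f_t(x)=\limsup_{j\to\infty}\frac{Y^1_{t-}(Q_j(x))}{X_{t-}(Q_j(x))}\in[0,1].
$$
This function is predictable. For each $t>0$, it is almost surely a density of $Y^1_t$ with respect to $X_t$. By Lemma 5, $f_t=1$ holds $Y^1_t$-a.e. and $f_t=0$ holds $Y^2_t$-a.e. Hence (2.4) gives $\widetilde M^1((1-f)h)=\widetilde M^2(fh)=0$ for every integrand $h$.

The identity $M^1+M^2=\widetilde M^1+\widetilde M^2$ holds on elementary integrands, and hence on all integrands. Therefore
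$$
\widetilde M^1(h)=M^1(fh)+M^2(fh). \tag{5.1}
$$
Moreover, if $h$ vanishes on $[0,s]$, then
$$
E\big[M^1(h)\,\big|\,\mathcal F_s\vee\sigma(X^2)\big]=0, \tag{5.2}
$$
where $\sigma(X^2)$ is generated by the entire path. Indeed, take an elementary $h$ on $(r,r']$ with $r\ge s$. Given $\mathcal F_r$, the variable $M^1(h)$ is centred and independent of the future of $X^2$. This proves (5.2) for elementary integrands, which suffices.

Define
$$
U_t=f_tX^1_t,\qquad U'_t=(1-f_t)X^2_t .
$$
These are the parts of the population on which the two colourings agree. For each $t>0$, almost surely
$$
U_t-U'_t=Y^1_t-X^2_t. \tag{5.3}
$$
We will show that $U_T=X^1_T$ for each $T>0$. Fix $\tau\in(0,T)$ and $\theta\in(0,1]$, and use the notation of Section 4.

**Step 2: one time step.** Fix $k<n$ and $x\in\mathbb R^d$. Write $a=a_k(x)$ and $b=b_k(x)$, and let
$$
h(r,y)=1_{(t_k,t_{k+1}]}(r)\,p_{t_k+2\delta-r}(x-y).
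$$
Apply (2.3) to $Y^1$ and to $X^2$. By (5.1) and (5.3),
$$
P_\delta(U-U')_{t_{k+1}}(x)=P_{2\delta}(U-U')_{t_k}(x)+M^1(fh)-M^2((1-f)h).
$$
Consequently
$$
P_\delta U_{t_{k+1}}(x)\ge P_{2\delta}U_{t_k}(x)+M^1(fh)-W,\qquad W:=b/\varepsilon+|M^2((1-f)h)|. \tag{5.4}
$$
We have $\varepsilon h\le\lambda$ and $E[\langle X^2,\varepsilon h\rangle|\mathcal F_{t_k}]=\delta b$. So (2.4) gives
$$
E[\varepsilon W|\mathcal F_{t_k}]\le b+\sqrt{3b}+6b\le9\sqrt b\qquad\text{on }\{b\le1\}. \tag{5.5}
$$

Let $\mathcal G=\mathcal F_{t_k}\vee\sigma(X^2)$ and $\overline W=E[W|\mathcal G]$. The left side of (5.4) is nonnegative, and $P_{2\delta}U_{t_k}(x)\le a/\varepsilon$. Using (5.2), we obtain
$$
\begin{aligned}
E[P_\delta U_{t_{k+1}}(x)\,|\,\mathcal G]&\ge\big(P_{2\delta}U_{t_k}(x)-\overline W\big)^+\\
&\ge1_{\{b\le1/K\}}P_{2\delta}U_{t_k}(x)-\varepsilon^{-1}1_{\{b\le1/K\}}\min(a,\varepsilon\overline W).
\end{aligned}\tag{5.6}
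$$
On $\{b\le1/K\}$,
$$
\min(a,9\sqrt b)\le9(1\wedge a)^{1/2}b^{1/4}\le9K^{-1/8}(1\wedge a)^{1/2}(1\wedge b)^{1/8}.
$$
Apply Jensen's inequality conditionally on $\mathcal F_{t_k}$ and use (5.5). The independence of $a$ and $b$ and Lemma 4 then give
$$
\varepsilon^{-1}E\big[1_{\{b\le1/K\}}\min(a,\varepsilon\overline W)\big]\le CK^{-1/8}\varepsilon, \tag{5.7}
$$
uniformly in $k$ and $x$.

**Step 3: iteration.** Take $\varphi\in C_c(\mathbb R^d)$ with $0\le\varphi\le1$. Define $\sigma(X^2)$-measurable functions by
$$
\chi_n=\varphi,\qquad\chi_k=P_\delta\big(1_{\{b_k\le1/K\}}\chi_{k+1}\big).
$$
They satisfy $0\le\chi_k\le P_{(n-k)\delta}\varphi$ and $\chi_0\ge P_{n\delta}\varphi-\pi$.

Multiply (5.6) by $\chi_{k+1}(x)$, take expectations and integrate in $x$. By (5.7) and the symmetry of $P_\delta$,
$$
E\int\chi_{k+1}\,P_\delta U_{t_{k+1}}\,dx\ \ge\ E\int\chi_k\,P_\delta U_{t_k}\,dx-CK^{-1/8}\varepsilon .
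$$
Sum over $k$. Since $U\le X^1$ and $X^1$ is independent of $\pi$,
$$
EU_T(P_\delta\varphi)\ge EU_{t_0}(P_{(n+1)\delta}\varphi)-\int P_{t_0+\delta}\mu_1\;E\pi\;dy-CK^{-1/8}\varepsilon/\delta .
$$

By (5.3), the mean measure of $U_{t_0}$ dominates $(P_{t_0}\mu_1-P_{t_0}\mu_2)^+dx$. So the first term on the right is at least
$$
\mu_1(P_{T+\delta}\varphi)-\|P_{t_0}\mu_1\wedge P_{t_0}\mu_2\|_1 .
$$
Let $\delta\to0$, using Lemma 6 and (3.2), and then let $\theta\to0$. This gives
$$
EU_T(\varphi)\ge\mu_1(P_T\varphi)-\|P_\tau\mu_1\wedge P_\tau\mu_2\|_1 .
$$
Since $\mu_1\perp\mu_2$, lower semicontinuity of total variation shows that, as $\tau\to0$,
$$
2\|P_\tau\mu_1\wedge P_\tau\mu_2\|_1=\mu_1(1)+\mu_2(1)-\|P_\tau(\mu_1-\mu_2)\|_1\longrightarrow0 .
$$

Thus $EU_T(\varphi)\ge EX^1_T(\varphi)$. As $U_T\le X^1_T$, we get $X^1_T=U_T\le Y^1_T$ almost surely. The measures $X^1_T$ and $Y^1_T$ have the same mean mass, so they are equal. Right-continuity finishes the proof. ∎

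## 6. Proof of Theorem 1(a)

**The colouring is a function of the sum.** We use the argument of Yamada and Watanabe [YW]. Let $X^1,X^2$ be independent $\psi$-SBMs started from $\mu_1\perp\mu_2$, and let $Z=X^1+X^2$. Let $(Y^1,Y^2)$ be a conditionally independent copy of $(X^1,X^2)$ given the whole path $Z$. Write $\mathcal A_t$ and $\mathcal B_t$ for the natural filtrations of the two pairs.

Given $\mathcal B_t$, the future of $Z$ is a $\psi$-SBM started from $Z_t$. Hence every bounded $\mathcal B_t$-measurable variable $\beta$ satisfies
$$
E[\beta|Z]=E[\beta|\mathcal F^Z_t]=:\bar\beta, \tag{6.1}
$$
and the same holds for $\mathcal A_t$.

Let $\alpha$ be bounded and $\mathcal A_t$-measurable, and let $G$ be a bounded function of $(X^1_{t+\cdot},X^2_{t+\cdot})$. Put $\bar G=E[G|\mathcal A_t]$. Since $\bar\beta$ is $\mathcal A_t$-measurable, conditional independence gives
$$
E[\alpha\beta G]=E[\alpha\bar\beta G]=E[\alpha\bar\beta\bar G]=E[\alpha\beta\bar G].
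$$
So $(X^1,X^2)$ is an $(\mathcal A_t\vee\mathcal B_t)$-pair. By symmetry, so is $(Y^1,Y^2)$. Proposition 7 gives $X^1=Y^1$, which means that the conditional law of $X^1$ given $Z$ is a point mass. By (6.1), $X^1_t$ is $\mathcal F^Z_t$-measurable.

**The flow is a function of $X$.** Return to $H$ and $X$. Fix $s<t$ and a Borel set $A$. Condition on $X_s$, and apply the preceding result to the pair in (F2). It shows that the conditional law of $X^{s,A}_t$ given $(X_r)_{s\le r\le t}$ is almost surely a point mass. Thus $X^{s,A}_t$ is $\mathcal F^X_t$-measurable, and so is $m_{s,t}(A)=X^{s,A}_t(1)$.

**The flow determines the ancestral lines.** Let $g^{s,A}$ be the density of $X^{s,A}_t$ with respect to $X_t$, computed along dyadic cubes. By (F2) and Lemma 5, $X^{s,A}_t\perp X^{s,A^c}_t$. Therefore $1_A(y_s)=g^{s,A}(y_t)$ for $H_t$-almost every $y$. For $s_1,\dots,s_j<t$ it follows that, almost surely,
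$$
H_t(y_{s_1}\in A_1,\dots,y_{s_j}\in A_j)=\int\prod_{i=1}^jg^{s_i,A_i}(x)\,X_t(dx).
$$
The right side is $\mathcal F^X_t$-measurable. Countably many such cylinder sets determine a finite measure on continuous paths stopped at $t$. Hence $H_t$ is $\mathcal F^X_t$-measurable. ∎

## 7. Proof of Theorem 1(b)

Assume now that (D) fails. Let $X^1,X^2$ be independent $\psi$-SBMs started from nonzero finite measures $\mu_1,\mu_2$, and let $H^1$ be the historical process of $X^1$. Fix $T>0$ and put $\tau=T/2$. In this section $\delta\in(0,1]$ is a free parameter. Define
$$
\ell_\delta(y)=\int_\tau^TP_\delta X^2_t(y_t)\,dt,\qquad D_\delta=H^1_T(\ell_\delta).
$$

**Lemma 8.** *The family $(D_\delta)_{0<\delta\le1}$ is uniformly integrable.*

*Proof.* Fix a continuous path $\xi$ and $\theta\in(0,1]$, and write $\ell=\ell_\delta(\xi)$. Apply (F1) to $X^2$ with $f_t(x)=\theta1_{[\tau,T]}(t)p_\delta(x-\xi_t)$. For $s\le T$ we have $u^f_s\le\theta G_s$, where
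$$
G_s(x)=\int_{s\vee\tau}^Tp_{t-s+\delta}(x-\xi_t)\,dt .
$$
Also $E\ell=\mu_2(G_0)$. The equation for $u^f$ and the bound $e^{-z}-1+z\le z^2$ give
$$
E[\theta\ell-1+e^{-\theta\ell}]\le\theta^2\mu_2(G_0)^2+\int_0^T\!\!\int P_s\mu_2(x)\,\psi(\theta G_s(x))\,dx\,ds. \tag{7.1}
$$
For $s\le\tau/2$ we have $G_s\le C$. For $s\ge\tau/2$ we have $P_s\mu_2\le C$.

Now let $\xi$ be Brownian. For a standard Brownian motion $B$,
$$
E\big[p_{r+\delta}(x-B_r)^2\big]\le(2\pi(r+\delta))^{-d/2}p_{2r+\delta}(x)\le4^d\,p_{4(r+\delta)}(x)^2 .
$$
By Minkowski's inequality, the $L^2$ norm of $G_s(x+\xi_s)$ under $\Pi_{\mu_1}/\mu_1(1)$ is at most
$$
\Gamma(x):=2^d\int_0^{T+1}p_{4r}(x)\,dr .
$$
By (2.2), the mean of $\psi(\theta G_s(x+\xi_s))$ is then at most $2\psi(\theta\Gamma(x))$. Integrating (7.1) over $\xi$ gives
$$
\Pi_{\mu_1}E[\theta\ell-1+e^{-\theta\ell}]\le C\Big(\theta^2+\psi(C\theta)+\int\psi(\theta\Gamma(x))\,dx\Big), \tag{7.2}
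$$
uniformly in $\delta$.

We have $\int\psi(\Gamma)\,dx<\infty$. For $d\le3$, this follows from (2.2) because $\Gamma\in L^1\cap L^2$. For $d\ge4$, the function $\Gamma$ is integrable and at most $C|x|^{2-d}$, so it follows from (2.2) and the failure of (D).

Since $\psi(\theta u)/\theta\downarrow0$ as $\theta\downarrow0$, dominated convergence shows that the right side of (7.2) is $o(\theta)$. As $z-1+e^{-z}\ge z/2$ for $z\ge2$, we conclude that
$$
\lim_{N\to\infty}\ \sup_\delta\ \Pi_{\mu_1}E\big[\ell_\delta1_{\{\ell_\delta>N\}}\big]=0 .
$$
Finally, $D_\delta\le NH^1_T(1)+H^1_T(\ell_\delta1_{\{\ell_\delta>N\}})$. The first term is integrable and does not depend on $\delta$. By independence and (F4) with $f=0$, the second has mean $\Pi_{\mu_1}E[\ell_\delta1_{\{\ell_\delta>N\}}]$. ∎

We next use immigration along a spine, in the spirit of [Ev]. The function $\psi'$ is the Laplace exponent of a subordinator $\Lambda$. Given a path $\xi$ on $[s,t]$, let $I[\xi]$ be the superprocess with immigration $\int_s^t\delta_{(r,\xi_r)}\,d\Lambda_r$. By (F1),
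$$
Ee^{-\langle I[\xi],f\rangle}=\exp\Big(-\int_s^t\psi'(u^f_r(\xi_r))\,dr\Big). \tag{7.3}
$$

Define a nonzero finite measure $Q$ as follows.

1. Choose $(t,x)$ according to $1_{[\tau,T]}(t)\,P_t\mu_1(x)\,P_t\mu_2(x)\,dt\,dx$.
2. Given $(t,x)$, take three independent paths. For $i=1,2$, the path $\xi^i$ on $[0,t]$ has law $\Pi_{\mu_i}(\,\cdot\mid\xi_t=x)$. The path $\xi^0$ on $[t,T]$ is a Brownian motion started at $x$.
3. Given these, take independent processes $I^j=I[\xi^j]$ for $j=0,1,2$, and an independent copy of $(X^1,X^2)$.

We identify a process $X$ with the space-time measure $X_t(dx)\,dt$. For càdlàg processes this loses no information.

**Lemma 9.** *Under $Q$, the laws of both*
$$
(X^1+I^1+I^0,\ X^2+I^2)\qquad\text{and}\qquad(X^1+I^1,\ X^2+I^2+I^0) \tag{7.4}
$$
*are absolutely continuous with respect to the law of $(X^1,X^2)$.*

*Proof.* Take $f^1,f^2$ as in (F1), and put $\Phi=\exp(-\langle X^1,f^1\rangle-\langle X^2,f^2\rangle)$. Define
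$$
A^i_t(x)=P_t\mu_i(x)\,Q\big[e^{-\langle I^i,f^i\rangle}\,\big|\,t,x\big]\quad(i=1,2),\qquad A^0_t(x)=Q\big[e^{-\langle I^0,f^1\rangle}\,\big|\,t,x\big].
$$
Apply (F4) to $H^1_T$ and to $X^2_t$. Using (7.3) and the Markov property of Brownian motion at time $t$, we get
$$
E[D_\delta\Phi]=E[\Phi]\int_\tau^T\!\!\int A^0_t(x)\,A^1_t(x)\,P_\delta A^2_t(x)\,dx\,dt .
$$
The function $A^0A^1$ is bounded, and $P_\delta A^2\to A^2$ in $L^1([\tau,T]\times\mathbb R^d)$. By Lemma 8 and the Dunford–Pettis theorem, $D_\delta$ converges weakly in $L^1$ to some $D\ge0$ along a sequence $\delta\to0$. Hence, for all $f^1,f^2$,
$$
E[D\Phi]=E[\Phi]\int_\tau^T\!\!\int A^0_tA^1_tA^2_t\,dx\,dt .
$$
The right side is the Laplace functional under $Q$ of the first pair in (7.4). So that pair has the law of $(X^1,X^2)$ under $D\cdot P$. Exchanging the indices $1$ and $2$ gives the claim for the second pair. ∎

The two pairs in (7.4) have the same sum. This has two consequences.

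**(i) $X^1_T(1)$ is not almost surely a function of $X^1+X^2$.** If it were, then by Lemma 9 the same formula would hold $Q$-a.e. for both pairs in (7.4). This would force $I^0_T(1)=0$, $Q$-a.e. But $\psi'\not\equiv0$, so $I^0_T(1)$ has positive (possibly infinite) mean.

**(ii) Under Grey's condition, the event that $X^1$ outlives $X^2$ is not almost surely determined by $X^1+X^2$.** Given $(t,x)$ and the three paths, the five processes in (7.4) are independent and die out in finite time. The process $I^0$ survives past any fixed time with positive probability, because its mean mass stays positive. So $I^0$ outlives the other four on a set of positive $Q$-measure. On this set, colour $1$ dies last in the first pair and colour $2$ dies last in the second. Lemma 9 gives a contradiction as in (i).

Now return to $H$ and $X$. Fix $0<s<t$ and a half-space $A$. The event $\{X_s(A)>0,\ X_s(A^c)>0\}$ has positive probability. Indeed, $X$ has the law of a sum of two independent copies started from $\mu/2$, and each copy charges any given half-space at time $s$ with positive probability.

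On this event, condition on $\mathcal F^H_s$. The past of $X$ is then fixed. By (F2), its future is the sum of the independent $\psi$-SBMs $X^1=X^{s,A}_{s+\cdot}$ and $X^2=X^{s,A^c}_{s+\cdot}$, whose initial measures are nonzero.

Since $m_{s,t}(A)=X^1_{t-s}(1)$, statement (i) shows that $m_{s,t}$ is not $\mathcal F^X_\infty$-measurable. Hence neither is $H_t$. Under Grey's condition, $\mathsf e_s\in A$ exactly when $X^1$ outlives $X^2$. So (ii) shows that $\mathsf e_s$ is not $\mathcal F^X_\infty$-measurable. ∎
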